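\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\crk}{corank}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\bias}{bias}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
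\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openprob}{Open Problem}

\begin{document}
\title{Light Codewords and Second Eigenvalue Multiplicity\\ of Weighted Cayley Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $\eps>0$ there are connected weighted Cayley graphs of bounded degree, on arbitrarily large groups $G$, whose second eigenvalue has multiplicity at least $|G|^{1-\eps}$. The degree depends only on $\eps$, the groups are $2$-groups, and the generators come in two families, one of which carries a small weight. The exponent far exceeds the $1/2$ that dimensions of irreducible representations can provide. The graphs are built from transitive sum-rank codes $C$ in which $|C|^{1-\eps}$ words have minimum weight. We obtain these codes by counting elements of prescribed local rank in a division algebra along a class field tower.
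\end{abstract}

\tableofcontents

\section{Introduction}

The top eigenvalue of a connected graph is simple, and it is natural to ask how badly simplicity can fail one step further down the spectrum. Jiang, Tidor, Yao, Zhang, and Zhao \cite{JTYZZ} showed, on the way to their solution of the equiangular lines problem, that the second eigenvalue of a connected bounded degree graph on $n$ vertices has multiplicity $O(n/\log\log n)$. McKenzie, Rasmussen, and Srivastava \cite{MRS} improved this to $n/\log^{1/5-o(1)}n$ for the normalized adjacency matrix, and asked whether the truth is $O(n^{1-c})$.

Both papers draw attention to Cayley graphs, where symmetry forces eigenvalues to repeat. The strongest published examples that we know of are due to Haiman, Schildkraut, Zhang, and Zhao.

\begin{theorem}[\cite{HSZZ}]\label{thm:hszz}
For infinitely many $n$ there is a connected $18$-regular Cayley graph on $n$ vertices with second eigenvalue multiplicity at least $n^{2/5}-1$. For infinitely many $n$ there is a connected graph of maximum degree $4$ on $n$ vertices with second eigenvalue multiplicity at least $\sqrt{n/\log_2 n}$.
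\end{theorem}

Both examples take their multiplicity from a single irreducible representation. As \cite{HSZZ} points out, this method stops at $\sqrt n$, the largest possible dimension of an irreducible representation of a group of order $n$.

We show that for random walks on finite groups with boundedly many generators, the exponent can be arbitrarily close to $1$. A symmetric probability measure $\mu$ on a finite group $G$ defines a \emph{weighted Cayley graph}, whose normalized adjacency matrix is
\[
(\tilde A_\mu\phi)(g)=\sum_{h\in G}\mu(h)\phi(gh).
\]
Its \emph{degree} is the size of the support of $\mu$, and it is connected when this support generates $G$. Write $\mu_S$ for the uniform measure on a multiset $S$.

\begin{theorem}\label{thm:main}
For every $0<\eps<1$ there is an integer $d=\exp(O(\eps^{-18}))$ with the following property. There are arbitrarily large finite $2$-groups $G$, with symmetric multisets $S_0,S_1\subset G$ of total size at most $d$, such that for every $0<\eta\le |G|^{-\eps}$ the weighted Cayley graph of
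\[
\mu=(1-\eta)\mu_{S_0}+\eta\,\mu_{S_1}
\]
is connected and the multiplicity of $\lambda_2(\tilde A_\mu)$ is at least $|G|^{1-\eps}$.
\end{theorem}

So no bound of the form $O_d(n^{1-c})$, with an absolute constant $c>0$, holds for weighted Cayley graphs of degree $d$, even on nilpotent groups. Letting $\eps$ tend to zero slowly gives multiplicity $n^{1-o(1)}$ with degree growing as slowly as we please. The multiplicity is exact and does not come from tuning, since it persists over a whole interval of values of $\eta$.

Theorem \ref{thm:main} has two limitations. The degree depends on $\eps$, and the weights are unbalanced. We show in Section \ref{sec:weights} that $\eta$ must tend to zero in our construction. In particular we do not settle the question for \emph{unweighted} Cayley graphs.

The graphs come from a new family of codes. Let $\Gamma$ be a finite group, and consider words $c=(c_\gamma)_{\gamma\in\Gamma}$ whose letters are $m\times m$ matrices over $\F_2$. The \emph{sum-rank weight} of $c$ is $\wt(c)=\sum_\gamma\rk c_\gamma$. A set of words is \emph{invariant} if it is preserved by left translation of the index $\gamma$.

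\begin{theorem}\label{thm:code}
For every integer $\kappa\ge3$ there are integers $2\le\rho\le m=O(\kappa^{18})$ and $\ell=O(\kappa^4)$ with the following property. For some $\ell$-generated $2$-groups $\Gamma$ of arbitrarily large order $s$, there are invariant subspaces $C_0\subset C\subset M_m(\F_2)^\Gamma$ with $[C:C_0]=2$ and $|C_0|\le 2^{\kappa ms}$ such that:
\begin{enumerate}
\item[(a)] every nonzero $c\in C$ has $\wt(c)\ge\rho s$;
\item[(b)] every nonzero $c\in C_0$ has $\wt(c)\ge\rho s+2$;
\item[(c)] at least $2^{(\kappa-2)ms}$ words $c\in C$ are \emph{flat}, meaning that $\rk c_\gamma=\rho$ for every $\gamma$.
\end{enumerate}
\end{theorem}

On a logarithmic scale, then, almost all of $C$ has minimum weight, while a subcode of index two contains no such word. The alphabet stays fixed as the length grows, and this is what bounds the degree in Theorem \ref{thm:main}.

To pass from the code to the graph, we take $G$ to be an extension of a lamplighter group over $\Gamma$ by a large abelian group. Fourier analysis splits $\tilde A_\mu$ into blocks indexed by quadratic polynomials whose quadratic parts are codewords. Each block is the lamplighter walk plus a weak potential. Matrices of equal rank differ by a change of basis, and the lamplighter graph allows an independent change of basis at every lamp. Hence all flat words give \emph{exactly} the same spectrum, although they are in general not related by the action of $G$. Properties (a) and (b), through first order perturbation theory, place their common top eigenvalue above all other nontrivial eigenvalues.

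Properties (a) and (b) follow from the product formula for the reduced norm of a division algebra. Property (c) lies deeper. Prescribing a kernel for each letter gives an overdetermined linear system, so flat words are not supplied by a dimension count. We count them instead by the equidistribution of a Hecke correspondence at many places at once.

This count is carried out in Section \ref{sec:count}. We apply it along a class field tower in Section \ref{sec:code} to prove Theorem \ref{thm:code}, and deduce Theorem \ref{thm:main} in Section \ref{sec:mult}. Section \ref{sec:mult} uses only the statement of Theorem \ref{thm:code} and can be read first. Sections \ref{sec:examples} and \ref{sec:open} contain two examples and some open problems.

\subsection{Related work}

\paragraph{Eigenvalue Multiplicity.}
Balla and Buci\'c \cite{BB} extend the upper bound of \cite{JTYZZ} to wider ranges of parameters. Lee and Makarychev \cite{LM} bound the multiplicity for a Cayley graph in terms of its doubling constant. The lower bound in \cite{MRS}, of order $n/\log^{3/2}n$, counts eigenvalues in a short interval and not exact coincidences.

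The closest construction to ours is that of \cite{HSZZ}. We take from it the idea of using a semidirect product in which one subgroup mixes quickly, with the remaining generators acting as a perturbation. There the perturbation is made weak either by enlarging the other generating set or by subdividing edges. We use a weight, which preserves transitivity.

\paragraph{Codes with Many Light Words.}
The second eigenvalue multiplicity of a Cayley graph of $\F_2^k$ is the number of minimum weight words in an associated code. Reed--Solomon codes have a great many such words, which is the source of the large multiplicities in Wenger graphs \cite{CLL}, but those graphs have unbounded degree. Ashikhmin, Barg, and Vl\u{a}du\c{t} \cite{ABV} used algebraic curves to find asymptotically good codes with exponentially many minimum weight words, disproving a conjecture of Kalai and Linial \cite{KL}. Theorem \ref{thm:code} is a sum-rank analogue with a nearly optimal exponent.

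\paragraph{Codes from Division Algebras.}
Our codes are subcodes of codes of the kind introduced by Berardini and Caruso \cite{BC}, which extend the linearized Reed--Solomon codes of Mart\'inez-Pe\~nas \cite{MP} to curves. The distance bound in Lemma \ref{lem:corank} is their argument. Maire and Page \cite{MaPa} construct sum-rank codes from unit groups of division algebras over number fields. Stichtenoth \cite{Sti} used Galois towers to obtain transitive codes, and the tower we use follows Serre \cite{Ser}.

\paragraph{Hecke Operators.}
Counting rational points through a spectral gap for Hecke operators is a standard method; see Clozel, Oh, and Ullmo \cite{COU}. The local estimate that we need is a case of Howe's argument with $\SL_2\ltimes k^2$, for which see \cite{HT,Oh}. We include its short proof.

\subsection{Notation}

\paragraph{Graphs.}
Loops and multiple edges are allowed. Eigenvalues are listed in decreasing order, $\lambda_1\ge\lambda_2\ge\cdots$. A multiset in a group is symmetric if each element has the same multiplicity as its inverse.

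\paragraph{Function Fields.}
For a place $\p$ of a function field $K$ over $\F_q$, we write $K_\p$, $\cO_\p$, and $\ord_\p$ for the completion, its ring of integers, and its normalized valuation. The ring of adeles is $\A$. We put $F=\F_q(t)$ and identify the rational places of $F$ with $\F_q\cup\{\infty\}$. The reduced norm of a central simple algebra is $\Nrd$; see \cite{Rei} for the basic facts about these algebras and their orders.

\section{Elements of Prescribed Rank in a Division Algebra}\label{sec:count}

This section contains the count behind Theorem \ref{thm:code}(c). Fix a prime power $q\ge16$, integers $r\ge3$ and $1\le\kappa<r$, and distinct elements $b_1,\dots,b_\sigma\in\F_q^\times$. Let $K/F$ be an extension of degree $N$ and genus $g$ in which all of $0,\infty,b_1,\dots,b_\sigma$ split completely. Then $K$ has constant field $\F_q$. Let $\Sigma$ be the set of the $\sigma N$ places above $b_1,\dots,b_\sigma$.

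Let $R$ be the ring of polynomials in $T$ over $\F_{q^r}$, with multiplication twisted by $Ta=a^qT$. Its center is $\F_q[t]$, where $t=T^r$. The cyclic algebra
\[
D=R\otimes_{\F_q[t]}K
\]
is central simple of degree $r$ over $K$. We use the following maximal orders $\Lambda_\p\subset D_\p=D\otimes_KK_\p$.
\begin{itemize}
\item If $\p$ lies above neither $0$ nor $\infty$, then $t$ is a unit at $\p$ and $\Lambda_\p:=R\otimes\cO_\p\cong M_r(\cO_\p)$, with $\Nrd$ corresponding to the determinant. For $\p$ above $b_j$ we have $\cO_\p=\F_q[[t-b_j]]$, and we use the same isomorphism at all such $\p$. Reducing modulo $\p$ gives a matrix $\alpha(\p)\in M_r(\F_q)$ for each $\alpha\in\Lambda_\p$.
\item If $\p$ lies above $0$ or $\infty$, then $D_\p$ is the division algebra of twisted Laurent series over $\F_{q^r}$ in $T$ or in $T^{-1}$, respectively. Its normalized valuation is $\val_\p=\ord_\p\circ\Nrd$, its residue field is $\F_{q^r}$, and we put $\Lambda_\p:=\{\val_\p\ge0\}$.
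\end{itemize}
In particular $D$ is a division algebra. Define the $\F_q$-vector spaces
\begin{align*}
\cL&=\{\alpha\in D:\ \alpha\in\Lambda_\p\text{ for all }\p\nmid\infty,\ \ \val_\p(\alpha)\ge-\kappa\sigma\text{ for all }\p\mid\infty\},\\
\cL_0&=\{\alpha\in\cL:\ \val_\p(\alpha)\ge1\text{ for all }\p\mid0\}.
\end{align*}

\begin{theorem}[Many Elements of Corank $\kappa$]\label{thm:count}
Suppose that $\sigma N\ge8r^2(g+N)$. There is an element $\alpha_0\in R\cap(\cL\setminus\cL_0)$ such that at least
\[
q^{(\kappa(r-\kappa)-1/4)\sigma N}
\]
elements $\alpha\in\alpha_0+\cL_0$ satisfy $\crk\alpha(\p)=\kappa$ for every $\p\in\Sigma$.
\end{theorem}

We first find one such element $\alpha_0$ by linear algebra in genus zero. The others will be the elements of $D$ that agree with $\alpha_0$ everywhere locally, up to multiplication on both sides by a compact group. Their number is an inner product on a compact adelic quotient. Each place of $\Sigma$ shrinks the error term in this inner product by a factor of about $\sqrt q$, and the hypothesis on $\sigma$ makes these savings outweigh the volume of the quotient.

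\begin{lemma}[Total Corank]\label{lem:corank}
Every nonzero $\alpha\in\cL$ satisfies $\sum_{\p\in\Sigma}\crk\alpha(\p)\le\kappa\sigma N$. If $\alpha\in\cL_0$, the sum is at most $\kappa\sigma N-N$. Moreover there is an $\alpha_0\in R\cap\cL$ such that
\begin{enumerate}
\item[(i)] $\crk\alpha_0(\p)=\ord_\p\Nrd\alpha_0=\kappa$ for $\p\in\Sigma$;
\item[(ii)] $\alpha_0\in\Lambda_\p^\times$ for every $\p\notin\Sigma$ with $\p\nmid\infty$. In particular $\alpha_0\notin\cL_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $D$ is a division algebra, $\Nrd\alpha$ is a nonzero element of $K$. Its poles lie above $\infty$ and have total order at most $\kappa\sigma N$. At $\p\in\Sigma$ it vanishes to order at least $\crk\alpha(\p)$, by the Smith normal form. If $\alpha\in\cL_0$, it also vanishes at the $N$ places above $0$. A nonzero function has as many zeros as poles, which gives both bounds.

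The elements of $R$ of degree at most $\kappa\sigma$ in $T$ lie in $\cL$ and form a space of dimension $r(\kappa\sigma+1)$ over $\F_q$. For such an element, $\alpha(\p)$ depends only on the point $b_j$ below $\p$. Asking that the first $\kappa$ columns of these $\sigma$ matrices vanish imposes $r\kappa\sigma$ linear conditions, so there is a nonzero solution $\alpha_0$. Its total corank is at least $\kappa\sigma N$. Hence equality holds throughout the count of zeros above, and this gives (i) and (ii).
\end{proof}

\begin{lemma}[Adjacent Lattices]\label{lem:angle}
Let $k$ be a nonarchimedean local field with ring of integers $\cO$, uniformizer $\pi$, and residue field $\F_q$. Let $r\ge3$, and let $U,U'\subset\SL_r(k)$ be the stabilizers of $\cO^r$ and of a lattice strictly between $\pi\cO^r$ and $\cO^r$. Consider a unitary representation of $\SL_r(k)$ with no nonzero invariant vector. If $\psi,\psi'$ are unit vectors fixed by $U,U'$ respectively, then $|\langle\psi,\psi'\rangle|\le2/\sqrt q$.
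\end{lemma}

\begin{proof}
Conjugating by an element of $U$, we may assume that the second lattice is $\diag(\pi,\dots,\pi,1,\dots,1)\cO^r$. The copy of $\SL_2(k)$ on the coordinates $1$ and $r$ normalizes the abelian group
\[
Z=\{I+xE_{1,2}+yE_{r,2}:x,y\in k\}\cong k^2,
\]
and acts on it in the standard way. Let $\mathcal E$ be the projection-valued measure on $\widehat Z\cong k^2$ given by the spectral theorem. By the Howe--Moore theorem \cite{HM}, matrix coefficients of the representation vanish at infinity, so no nonzero vector is fixed by $Z$. Thus $\mathcal E(\{0\})=0$, and $\mathcal E$ pushes forward to an $\SL_2(k)$-equivariant projection-valued measure on $\mathbb P^1(k)$.

Now $\mathbb P^1(k)$ is the boundary of the $(q+1)$-regular tree of $\SL_2(k)$. The groups $U\cap\SL_2(k)$ and $U'\cap\SL_2(k)$ are the stabilizers of adjacent vertices $o$ and $o'$, and each permutes the $q+1$ branches at its vertex transitively. Let $\Omega$ be the set of ends reached from $o$ through $o'$. By invariance,
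\[
\|\mathcal E(\Omega)\psi\|^2=\|\mathcal E(\Omega^c)\psi'\|^2=\frac1{q+1}.
\]
Therefore $|\langle\psi,\psi'\rangle|\le\|\mathcal E(\Omega)\psi\|+\|\mathcal E(\Omega^c)\psi'\|\le2/\sqrt q$.
\end{proof}

Let $\bG$ be the algebraic group over $K$ of elements of $D$ of reduced norm one, and let $Y=\bG(K)\backslash\bG(\A)$. We quote two facts about it.
\begin{itemize}
\item \emph{Strong approximation} \cite{Pra}. If $\bG(K_\p)$ is not compact, then $\bG(K)\bG(K_\p)$ is dense in $\bG(\A)$.
\item \emph{The mass formula} \cite{DVG}, in the form given in \cite[Section 3]{WY}. Let $U^{\max}=\prod_\p(\Lambda_\p\cap\bG(K_\p))$. Our algebra is a division algebra locally at $2N$ rational places and is split elsewhere, so for any Haar measure
\begin{equation}\label{eqn:mass}
\frac{\vol(Y)}{\vol(U^{\max})}=\prod_{i=1}^{r-1}\zeta_K(-i)\cdot\prod_{i=1}^{r-1}(q^i-1)^{2N}.
\end{equation}
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:count}]
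Take $\alpha_0$ from Lemma \ref{lem:corank}. Let $U=\prod_\p U_\p$ be the subgroup of $U^{\max}$ defined by $\val_\p(u-1)\ge1$ for all $\p\mid0$, and let $U'=\alpha_0U\alpha_0^{-1}$.

For $\p\notin\Sigma$ we have $U'_\p=U_\p$. Indeed $U_\p$ is normal in $D_\p^\times$ if $\p$ lies above $0$ or $\infty$, and otherwise $\alpha_0\in\Lambda_\p^\times$. For $\p\in\Sigma$, Lemma \ref{lem:corank}(i) says that $\alpha_0\cO_\p^r$ contains $\p\cO_\p^r$ and has colength $\kappa$ in $\cO_\p^r$. The groups $U_\p,U'_\p$ are the stabilizers of these two lattices. Their intersection has the same index in each of them, namely the number of $\kappa$-dimensional subspaces of $\F_q^r$. Hence
\begin{equation}\label{eqn:index}
[U:U\cap U']=[U':U\cap U']\ge q^{\kappa(r-\kappa)\sigma N}.
\end{equation}
Normalize Haar measure so that $\vol(U)=\vol(U')=1$, and put $M=\vol(Y)$.

\medskip\noindent\emph{Step 1.} We reduce the count to an inner product. Let $\mathcal N=|\bG(K)\cap UU'|$. If $\xi\in\bG(K)\cap UU'$, then $\alpha=\xi\alpha_0$ is an element of $D$ lying in $U\alpha_0U$. It therefore belongs to $\cL$, has corank $\kappa$ at each $\p\in\Sigma$, and satisfies $\val_\p(\alpha-\alpha_0)\ge1$ for $\p\mid0$. So it suffices to bound $\mathcal N$ from below.

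If $\xi\in\bG(K)\cap U$, then $\Nrd(\xi-1)$ has no poles and vanishes above $0$, which forces $\xi=1$. Conjugating by $\alpha_0$ shows that $\bG(K)\cap U'$ is trivial as well. Thus $U$ and $U'$ inject into $Y$. Let $\phi,\phi'\in L^2(Y)$ be the indicator functions of their images. Each has integral $1$ and norm $1$. The set $U\cap\xi U'$ is a coset of $U\cap U'$ if $\xi\in UU'$ and is empty otherwise, so
\begin{equation}\label{eqn:inner}
\langle\phi,\phi'\rangle=\sum_{\xi\in\bG(K)}\vol(U\cap\xi U')=\frac{\mathcal N}{[U:U\cap U']}.
\end{equation}

\medskip\noindent\emph{Step 2.} We estimate the inner product. Let $L^2_0(Y)$ be the space of functions of mean zero. For $\p\in\Sigma$, it contains no nonzero vector invariant under $\bG(K_\p)\cong\SL_r(K_\p)$. To see this, average such a vector over a compact open subgroup of $\bG(\A)$. The result is continuous and is still invariant under the normal subgroup $\bG(K_\p)$. By strong approximation it is constant, and hence zero. Letting the compact open subgroup shrink proves the claim.

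Let $\Pi_\p,\Pi'_\p$ be the orthogonal projections of $L^2_0(Y)$ onto the vectors fixed by $U_\p,U'_\p$. Lemma \ref{lem:angle} gives $\|\Pi_\p\Pi'_\p\|\le2/\sqrt q\le q^{-1/4}$. Put $\phi_0=\phi-1/M$ and $\phi_0'=\phi'-1/M$. These are fixed by $U$ and $U'$ respectively, and have norm at most $1$. Projections at different places commute, so
\begin{equation}\label{eqn:error}
\Big|\langle\phi,\phi'\rangle-\frac1M\Big|=\Big|\Big\langle\phi_0,\prod_{\p\in\Sigma}(\Pi_\p\Pi'_\p)\,\phi'_0\Big\rangle\Big|\le q^{-\sigma N/4}.
\end{equation}

\medskip\noindent\emph{Step 3.} We bound the volume. By the Riemann hypothesis for curves,
\[
|\zeta_K(-i)|\le(1+q^{i+1/2})^{2g}\le q^{(2i+2)g}\qquad(i\ge1),
\]
so the first product in \eqref{eqn:mass} is at most $q^{2r^2g}$. The second is at most $q^{r(r-1)N}$. Also $[U^{\max}:U]\le q^{rN}$, since the quotient embeds in $(\F_{q^r}^\times)^N$. Altogether
\[
2M\le2q^{2r^2g+r^2N}\le q^{2r^2(g+N)}\le q^{\sigma N/4}.
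\]
Now \eqref{eqn:error} gives $\langle\phi,\phi'\rangle\ge1/(2M)\ge q^{-\sigma N/4}$. The theorem follows from \eqref{eqn:index} and \eqref{eqn:inner}.
\end{proof}

\section{Codes with Many Light Words}\label{sec:code}

We now prove Theorem \ref{thm:code}. We need fields $K$ that satisfy the hypothesis of Theorem \ref{thm:count} and have large Galois groups with boundedly many generators. These come from the Golod--Shafarevich criterion for function fields, in the following form (see \cite{Ser}, \cite{Sch}, or \cite[Appendix]{EHK}).

\begin{quote}
Let $K_0$ be a function field over $\F_q$ and $S$ a nonempty set of rational places. Suppose $K_0$ has an unramified extension with Galois group $(\Z/2)^k$ in which $S$ splits completely, where $k\ge2+2\sqrt{|S|+1}$. Then the maximal unramified pro-$2$ extension of $K_0$ in which $S$ splits completely is infinite.
\end{quote}

\begin{lemma}[Tower]\label{lem:tower}
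Let $\nu\ge100$ be a multiple of $10$, and put $\sigma=\nu^2/10$, $e=\sigma+2$, and $q=2^e$. There are distinct $b_1,\dots,b_\sigma\in\F_q^\times$, a quadratic extension $K_0/F$, and Galois extensions $K/K_0$ of arbitrarily large degree $s$, such that:
\begin{enumerate}
\item[(i)] $0,\infty,b_1,\dots,b_\sigma$ split completely in $K$;
\item[(ii)] $K$ has genus $s(\nu-2)+1$;
\item[(iii)] $\mathrm{Gal}(K/K_0)$ is a $2$-group generated by $2\nu$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose distinct $a_1,\dots,a_\nu,b_1,\dots,b_\sigma\in\F_q^\times$. For each $i$, choose $w_i\in\F_q^\times$ with
\[
\Tr_{\F_q/\F_2}\big(w_i/(b-a_i)\big)=0\qquad\text{for all }b\in\{0,b_1,\dots,b_\sigma\}.
\]
This is possible because there are only $\sigma+1<e$ linear conditions over $\F_2$. Let $y_i^2+y_i=w_i/(t-a_i)$, and put
\[
L=F(y_1,\dots,y_\nu),\qquad K_0=F(y_1+\dots+y_\nu).
\]
Every nonempty sum of the functions $w_i/(t-a_i)$ has a simple pole, so $\mathrm{Gal}(L/F)\cong(\Z/2)^\nu$. The places $0,\infty,b_1,\dots,b_\sigma$ split in each $F(y_i)$, and hence split completely in $L$. The Riemann--Hurwitz formula shows that $K_0$ has genus $\nu-1$. For each $i$ we have $L=K_0(y_j:j\ne i)$, and $F(y_j)/F$ is ramified only at $a_j$. So $L/K_0$ is unramified, with group $(\Z/2)^{\nu-1}$.

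Let $S$ be the set of the $2\sigma+4$ places of $K_0$ above $0,\infty,b_1,\dots,b_\sigma$. Since $\nu\ge100$, we have $\nu-1\ge2+2\sqrt{\nu^2/5+5}$, and the criterion gives an infinite pro-$2$ extension. By class field theory, the abelianization of its Galois group is a quotient of the group of degree zero divisor classes of $K_0$. That group is generated by $2(\nu-1)$ elements. By the Burnside basis theorem, so is every finite quotient of the Galois group. We take for $K$ the finite Galois subextensions. These are unramified over $K_0$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:code}]
Set $r=\kappa^2$ and $\nu=80r^2$, and take $\sigma,e,q,K$ from Lemma \ref{lem:tower}. Let $\Gamma=\mathrm{Gal}(K/K_0)$ and $\ell=2\nu$. We have $N=[K:F]=2s$, $\sigma=8r^2\nu$, and $g+N=s\nu+1\le N\nu$. So Theorem \ref{thm:count} applies. Put
\[
m=2\sigma re,\qquad\rho=2\sigma(r-\kappa)e.
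\]
Then $m=O(r^9)=O(\kappa^{18})$ and $2^{ms}=q^{r\sigma N}$.

The group $\Gamma$ acts freely on $\Sigma$. Choose representatives $\p_1,\dots,\p_{2\sigma}$ of the orbits. For $\alpha\in\cL$, let $c(\alpha)_\gamma$ be the block diagonal matrix with blocks $\alpha(\gamma\p_1),\dots,\alpha(\gamma\p_{2\sigma})$, regarded as an $\F_2$-linear map of $\F_q^{2\sigma r}\cong\F_2^m$. The map $\alpha\mapsto c(\alpha)$ is additive, and
\[
\wt(c(\alpha))=e\Big(r\sigma N-\sum_{\p\in\Sigma}\crk\alpha(\p)\Big).
\]
By Lemma \ref{lem:corank}, this is at least $\rho s$ for nonzero $\alpha\in\cL$, and at least $\rho s+eN$ for nonzero $\alpha\in\cL_0$. In particular the map is injective. Define
\[
C_0=c(\cL_0),\qquad C=c(\cL_0)\cup c(\alpha_0+\cL_0).
\]
Then $[C:C_0]=2$, and (a) and (b) hold.

The action of $\Gamma$ on $D=R\otimes K$ preserves $\cL_0$, fixes $\alpha_0\in R$, and satisfies $(\gamma\alpha)(\gamma\p)=\alpha(\p)$. Hence $c(\gamma\alpha)_{\gamma'}=c(\alpha)_{\gamma^{-1}\gamma'}$, and both codes are invariant.

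By Lemma \ref{lem:corank} again, an element of $\cL_0$ is determined by the first $\kappa$ columns of its matrices $\alpha(\p)$. So $|C_0|\le q^{\kappa r\sigma N}=2^{\kappa ms}$. Finally, each element counted in Theorem \ref{thm:count} gives a flat word. Since $\kappa^2=r$, their number is at least
\[
q^{(\kappa r-r-1/4)\sigma N}\ge q^{(\kappa-2)r\sigma N}=2^{(\kappa-2)ms}.\qedhere
\]
\end{proof}

\section{Lower Bound on Eigenvalue Multiplicity}\label{sec:mult}

We prove the following more precise form of Theorem \ref{thm:main}.

\begin{theorem}[Detailed Theorem \ref{thm:main}]\label{thm:detailed}
Let $\kappa,m,\rho,\ell,\Gamma,C_0,C$ be as in Theorem \ref{thm:code}, with $s=|\Gamma|$ sufficiently large in terms of $\kappa$. There are a $2$-group $G$ with
\[
2^{(\kappa+2)ms}\le|G|\le2^{(\kappa+5)ms}
\]
and symmetric multisets $S_0,S_1\subset G$ of sizes $4^m+2\ell$ and $2\cdot4^m$ with the following property. For every $0<\eta\le2^{-2ms}$, the weighted Cayley graph of $\mu=(1-\eta)\mu_{S_0}+\eta\mu_{S_1}$ is connected, and $\lambda_2(\tilde A_\mu)$ has multiplicity at least $2^{(\kappa-2)ms}$.
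\end{theorem}

Theorem \ref{thm:main} follows on taking $\kappa=\lceil7/\eps\rceil$, since then $(\kappa-2)/(\kappa+5)\ge1-\eps$ and $|G|^{-\eps}\le2^{-2ms}$.

\paragraph{The Group.}
Let $A=\F_2^m\times\F_2^m$ and $X=A^\Gamma$, and write $x=(u_\gamma,v_\gamma)_{\gamma\in\Gamma}$ for an element of $X$. The group $\Gamma$ acts on $X$ by $(\gamma x)_{\gamma'}=x_{\gamma^{-1}\gamma'}$. We identify $A$ with the elements of $X$ supported at the identity. The lamplighter group $H=X\rtimes\Gamma$ acts on $X$ by $(x,\gamma)y=x+\gamma y$.

For $c\in C$, put $Q_c(x)=\sum_\gamma u_\gamma^Tc_\gamma v_\gamma$. Let $\cF$ be the space of functions $f:X\to\F_2$ of the form
\[
f=Q_c+(\text{an affine function}),\qquad c\in C.
\]
The word $c=c(f)$ is determined by $f$. For $h=(x,\gamma)\in H$, the function $f\circ h$ again lies in $\cF$, and
\begin{equation}\label{eqn:shift}
c(f\circ h)_{\gamma'}=c(f)_{\gamma\gamma'}.
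\end{equation}
Let $V$ be the dual space of $\cF$, with the action $(hw)(f)=w(f\circ h)$, and define
\[
G=V\rtimes H.
\]
This is a $2$-group of order $2|C|\cdot4^{ms}\cdot4^{ms}s$. The bounds on $|G|$ follow from $2^{(\kappa-2)ms}\le|C|\le2^{\kappa ms+1}$ and $4s\le2^{ms}$.

\paragraph{The Generators.}
Let $S_0\subset H$ consist of all elements of $A$, together with $\ell$ generators of $\Gamma$ and their inverses. Thus a step from $(x,\gamma)$ either rerandomizes the coordinate $x_\gamma$ or moves $\gamma$.

For $y\in X$, let $t_y\in V$ be evaluation at $y$. Let $z\in V$ be the functional with $z(f)=0$ if $c(f)\in C_0$ and $z(f)=1$ otherwise. It is fixed by $H$, because $C_0$ is invariant. Let $S_1\subset V$ consist of $4^m$ copies of $t_0$, together with the $4^m$ elements
\[
z+t_{(u,0)}+t_{(0,v)}+t_{(u,v)},\qquad(u,v)\in A.
\]
Every element of $V$ is its own inverse, so $S_1$ is symmetric.

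\medskip
Let $P_0$ be the transition matrix of the walk on $H$ with step distribution $\mu_{S_0}$.

\begin{lemma}[Block Decomposition]\label{lem:blocks}
The matrix $\tilde A_\mu$ is unitarily equivalent to the direct sum, over $f\in\cF$, of the operators
\[
B_f=(1-\eta)P_0+\eta W_f\quad\text{on }\ell^2(H),
\]
where $W_f$ is multiplication by the function
\begin{equation}\label{eqn:W}
W_f(x,\gamma)=(-1)^{f(x)}\cdot\frac{1+(-1)^{z(f)}\,2^{-\rk c(f)_\gamma}}2.
\end{equation}
\end{lemma}

\begin{proof}
The space $\ell^2(G)$ is the orthogonal sum, over $f\in\cF$, of the spaces of functions $(w,h)\mapsto(-1)^{w(f)}\phi(h)$ with $\phi\in\ell^2(H)$. Right translation by $h'\in H$ replaces $\phi(h)$ by $\phi(hh')$. Right translation by $w'\in V$ multiplies $\phi(h)$ by $(-1)^{w'(f\circ h)}$. Let $h=(x,\gamma)$. Then $t_0(f\circ h)=f(x)$, and by \eqref{eqn:shift},
\[
\big(z+t_{(u,0)}+t_{(0,v)}+t_{(u,v)}\big)(f\circ h)=z(f)+f(x)+u^Tc(f)_\gamma v.
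\]
Since $\E_{u,v}(-1)^{u^TBv}=2^{-\rk B}$ for every matrix $B$, averaging over $S_1$ gives \eqref{eqn:W}.
\end{proof}

Call $f\in\cF$ \emph{extremal} if $f(x)=Q_c(x+x_0)$ for some flat word $c$ and some $x_0\in X$. By Theorem \ref{thm:code}(b), an extremal $f$ has $z(f)=1$. The next lemma is the source of the exact multiplicity.

\begin{lemma}[Change of Basis]\label{lem:gauge}
For every $\eta$, the operators $B_f$ with $f$ extremal all have the same spectrum.
\end{lemma}

\begin{proof}
Let $f=Q_c(\cdot+x_0)$ and $f'=Q_{c'}(\cdot+x_0')$ be extremal. The matrices $c_\gamma$ and $c'_\gamma$ have equal rank, so $c'_\gamma=a_\gamma^Tc_\gamma b_\gamma$ for some $a_\gamma,b_\gamma\in\GL_m(\F_2)$. Let $L$ be the linear map of $X$ sending each $(u_\gamma,v_\gamma)$ to $(a_\gamma u_\gamma,b_\gamma v_\gamma)$. Then $Q_c\circ L=Q_{c'}$. Define a permutation of $H$ by
\[
\Phi(x,\gamma)=\big(L(x+x_0')+x_0,\ \gamma\big).
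\]
It acts on each coordinate of $x$ separately by a bijection, and it does not involve $\gamma$. So it commutes with rerandomizing $x_\gamma$ and with moving $\gamma$, and hence with $P_0$. By \eqref{eqn:W} we have $W_f\circ\Phi=W_{f'}$. Thus $\Phi$ conjugates $B_f$ to $B_{f'}$.
\end{proof}

It remains to compare the extremal blocks with the others. Let $\theta_f$ be the mean of $W_f$ over $H$, and put
\[
\theta^*=2^{-\rho s-1}(1-2^{-\rho}),\qquad\tau=2^{-\rho s-\rho-2}/s.
\]

\begin{lemma}[Mean of the Potential]\label{lem:mean}
If $f$ is extremal then $\theta_f=\theta^*$. If $f\ne0$ is not extremal then $\theta_f\le\theta^*-\tau$.
\end{lemma}

\begin{proof}
Write $c=c(f)$ and $\bias(f)=\E_x(-1)^{f(x)}$. By \eqref{eqn:W},
\begin{equation}\label{eqn:theta}
\theta_f=\bias(f)\cdot\frac{1+(-1)^{z(f)}\,\E_\gamma2^{-\rk c_\gamma}}2,
\end{equation}
and the second factor lies in $[0,1]$.

Let $B$ be the block diagonal matrix with blocks $c_\gamma$, so that $\rk B=\wt(c)$. Write $f=u^TBv+u^Ta+b^Tv+f(0)$. Averaging first over $u$ shows that $\bias(f)=0$ unless $a=Bv_0$ and $b=B^Tu_0$ for some $u_0,v_0$. In that case $f$ is a translate of $Q_c$ plus a constant. Hence $\bias(f)>0$ if and only if $f$ is a translate of $Q_c$, and then $\bias(f)=2^{-\wt(c)}$. This gives $\theta_f=\theta^*$ for extremal $f$.

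Now let $f\ne0$ not be extremal. Since $\rho\ge2$, we have $\theta^*-\tau\ge(\frac38-\frac1{16})2^{-\rho s}>2^{-\rho s-2}$. If $\bias(f)\le0$ we are done, so assume that $f$ is a translate of $Q_c$. Then $c$ is nonzero and not flat. By Theorem \ref{thm:code}(a) there are three cases.

If $\wt(c)\ge\rho s+2$, then $\theta_f\le2^{-\rho s-2}$.

If $\wt(c)=\rho s+1$, then $z(f)=1$ by Theorem \ref{thm:code}(b). The second factor in \eqref{eqn:theta} is at most $1/2$, and again $\theta_f\le2^{-\rho s-2}$.

If $\wt(c)=\rho s$, then $z(f)=1$ as before. The integers $j_\gamma=\rho-\rk c_\gamma$ sum to zero, and at least one of them is positive. Every integer $j$ satisfies $2^j\ge1+j/2$, with a surplus of at least $1/2$ when $j\ge1$. So $\E_\gamma2^{-\rk c_\gamma}\ge2^{-\rho}(1+1/(2s))$, and \eqref{eqn:theta} gives $\theta_f\le\theta^*-\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:detailed}]
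\emph{Step 1.} We bound the spectral gap of $P_0$. The Cayley graph of $(H,S_0)$ has diameter at most $4s$: one tours a spanning tree of the Cayley graph of $\Gamma$, sets each lamp along the way, and then walks to the desired position. The standard diameter bound for random walks on groups \cite{DSC} gives
\[
\lambda_2(P_0)\le1-\delta,\qquad\delta:=\frac1{16s^2|S_0|}.
\]
Since $\rho\le m$, for large $s$ we have
\begin{equation}\label{eqn:eta}
\eta\le2^{-2ms}<\delta\tau/2\le\delta/8.
\end{equation}

\medskip\noindent\emph{Step 2.} We locate the top two eigenvalues of each block. Give $\ell^2(H)$ the inner product of the uniform probability measure. Write a real unit vector as $\phi=a\one+b\psi$, where $\psi\perp\one$ is a unit vector. Since $|W_f|\le1$,
\begin{align*}
\langle\phi,B_f\phi\rangle&\le(1-\eta)(1-\delta b^2)+\eta\,(a^2\theta_f+2|ab|+b^2)\\
&\le1-\eta+\eta\theta_f+2\eta|b|-\big((1-\eta)\delta-2\eta\big)b^2\\
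&\le1-\eta+\eta\theta_f+2\eta|b|-\delta b^2/2.
\end{align*}
Maximizing over $b$ for the upper bound and testing on $\phi=\one$ for the lower bound, we obtain
\begin{equation}\label{eqn:top}
1-\eta+\eta\theta_f\ \le\ \lambda_1(B_f)\ \le\ 1-\eta+\eta\theta_f+2\eta^2/\delta.
\end{equation}
Taking $a=0$ in the first line and using the Courant--Fischer theorem gives
\begin{equation}\label{eqn:second}
\lambda_2(B_f)\le1-(1-\eta)\delta<1-\eta.
\end{equation}

\medskip\noindent\emph{Step 3.} We compare the blocks. By Lemma \ref{lem:gauge}, the extremal blocks have a common top eigenvalue $\lambda^*$. By \eqref{eqn:eta}, the error term in \eqref{eqn:top} is less than $\eta\tau$. Lemma \ref{lem:mean} therefore gives
\[
1-\eta<1-\eta+\eta\theta^*\le\lambda^*<1-\eta+\eta(\theta^*+\tau)<1.
\]
It also gives $\lambda_1(B_f)<1-\eta+\eta\theta^*\le\lambda^*$ for every nonzero $f$ that is not extremal. For $f=0$ we have $W_0=1$, so $\lambda_1(B_0)=1$. By \eqref{eqn:second}, every eigenvalue of every block other than its top one is less than $\lambda^*$.

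By Lemma \ref{lem:blocks}, the eigenvalue $1$ of $\tilde A_\mu$ is thus simple, so the graph is connected. The next eigenvalue is $\lambda^*$, and its multiplicity is the number of extremal $f$. The functions $Q_c$ with $c$ flat are distinct and extremal, and by Theorem \ref{thm:code}(c) there are at least $2^{(\kappa-2)ms}$ of them.
\end{proof}

\section{Examples}\label{sec:examples}

The following two computations, both in the groups of Section \ref{sec:mult}, show where the weights are needed and how the construction differs from Theorem \ref{thm:hszz}.

\subsection{Comparable Weights}\label{sec:weights}

Lemma \ref{lem:gauge} holds for every $\eta$. So the extremal blocks share a top eigenvalue $\lambda^*$ of very high multiplicity even when all generators have equal weight. It is then no longer the second eigenvalue.

\begin{prop}
If $2/s<\eta<1$, then $\lambda^*<\lambda_2(\tilde A_\mu)$.
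\end{prop}

\begin{proof}
For extremal $f$ we have $|W_f|\le1/2$, so $\lambda^*\le1-\eta/2<1-1/s$. Now let $f$ be a nonzero linear function of the single coordinate $x_{\gamma_0}$. Then $W_f(x,\gamma)=(-1)^{f(x)}$. Let $\phi$ be the indicator function of $\{(x,\gamma):f(x)=0\}$. We have $W_f\phi=\phi$, and a step of $P_0$ can leave this set only when $\gamma=\gamma_0$. Hence $\lambda_1(B_f)\ge1-1/s$. This block is orthogonal to the constant functions on $G$, so $\lambda_2(\tilde A_\mu)\ge1-1/s$.
\end{proof}

\subsection{Small Representations}

The eigenspaces in Theorem \ref{thm:hszz} are large because they contain one large irreducible representation. Ours contain none.

\begin{prop}
With $\kappa=\lceil7/\eps\rceil$, every irreducible complex representation of $G$ has dimension at most $|G|^{\eps}$.
\end{prop}

\begin{proof}
The dimension is at most the index of any abelian subgroup. The subgroup $V$ has index $4^{ms}s\le2^{3ms}\le|G|^{3/(\kappa+2)}$.
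\end{proof}

An irreducible representation occurs in $\ell^2(G)$ as many times as its dimension. So the second eigenspace contains at least $|G|^{1-3\eps}$ pairwise inequivalent irreducible representations.

\section{Open Problems}\label{sec:open}

We end with the questions that Theorem \ref{thm:main} leaves unanswered.

\subsection*{Removing the Weights}
The extremal blocks beat the others by a margin of order $\eta\tau$, where $\tau$ is exponentially small in $s$. The weight $\eta$ is used to make the second order terms smaller still.

\begin{openprob}
For every $\eps>0$, are there arbitrarily large connected unweighted Cayley graphs, of degree bounded in terms of $\eps$, with second eigenvalue multiplicity at least $n^{1-\eps}$?
\end{openprob}

\subsection*{Fixed Degree}
Lemma \ref{lem:gauge} needs every element of the lamp group $A$ to be a generator, and $A$ grows as $\eps$ decreases.

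\begin{openprob}
Fix $d$. Is there a constant $c(d)>0$ such that every connected weighted Cayley graph of degree at most $d$ on $n$ vertices has second eigenvalue multiplicity $O_d(n^{1-c(d)})$?
\end{openprob}

By Theorem \ref{thm:main}, any such constant must satisfy $c(d)=O((\log d)^{-1/18})$. We have made no attempt to optimize the exponent $1/18$.

\subsection*{The Hamming Metric}
A kernel of dimension $\kappa$ in an $r\times r$ matrix can be chosen in about $q^{\kappa(r-\kappa)}$ ways, and this freedom is what makes flat words so numerous. It has no obvious counterpart for the Hamming weight.

\begin{openprob}
For every $\eps>0$, is there an asymptotically good family of linear codes $C$ over a fixed field in which $|C|^{1-\eps}$ words have minimum Hamming weight?
\end{openprob}

\end{document}
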